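\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\Hq}{\mathbb H}\newcommand{\E}{\mathbb E}\newcommand{\Ss}{\mathbb S}
\newcommand{\cS}{\mathcal S}\newcommand{\ffi}{\varphi}
\newcommand{\bra}{\langle}\newcommand{\ket}{\rangle}
\newcommand{\tr}{\operatorname{tr}}\newcommand{\diag}{\operatorname{diag}}
\newcommand{\im}{\operatorname{Im}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{rems}[thm]{Remarks}

\begin{document}
\title{Continuous Spectrum for Random Quantum Walks on the Square Lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We exhibit a family of four-state, nearest neighbor quantum walks on $\Z^2$ with iid coins whose spectrum is almost surely purely continuous on the whole unit circle. The walks have no drift, all their states communicate, and there is no small parameter. Their mean return probability, averaged up to time $t$, is $O(t^{-1/2}\log t)$, and their spectral measures have Hausdorff dimension at least $1/2$. These facts follow from an estimate on the non-unitary band matrices obtained by restricting the walks to boxes. The proof rests on a hidden symmetry of the disorder under M\"obius transformations of $\R^3$.

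\medskip\noindent{\bf Keywords.} Random quantum walks, non-unitary band matrices, delocalization.
\end{abstract}

\section{Introduction}

The basic question about a random quantum walk is whether the disorder traps the walker. On $\Z$ it does, apart from degenerate coins \cite{JM,ASW}. In higher dimensions, localization is known for coins close to those which confine the walker to short cycles \cite{J,ABJ,JSW}. Continuous spectrum was obtained by Hamza and Joye on trees \cite{HJ2} and, in \cite{HJ1}, for a family of walks on $\Z^2$ as well. The method of \cite{HJ1} is to compress the walk to a subspace and to read its spectral type off the resulting non-unitary band matrix. It applies because a walker that leaves a horizontal line never comes back to it.

Once returns are allowed, dimension two is the delicate one. For the Anderson model with uniform potential, two recent preprints establish absolutely continuous spectrum at weak disorder when $d\geq3$ \cite{O1}, and pure point spectrum at every disorder when $d=2$ \cite{O2}. Hikami, Larkin and Nagaoka \cite{HLN} predicted an exception to planar localization: systems with a time reversal symmetry of square $-1$ can be metallic. Network models with this symmetry have been studied numerically, see \cite{OFRM}. On the rigorous side, topological arguments yield transport near particular energies of planar systems \cite{GKS}, but they do not rule out a basis of eigenvectors.

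In this paper we prove spectral delocalization for an explicit family of walks on $\Z^2$ with this symmetry. We know of no earlier example of an iid walk on $\Z^2$ with continuous spectrum in which all states communicate and there is no drift. As in \cite{HJ1}, we go through non-unitary compressions of the walk, now to large boxes.

\subsection{Main results}

The Hilbert space $l^2(\Z^2)\otimes\C^4$ has the canonical basis $x\otimes\tau$, where $x\in\Z^2$ and $\tau$ runs over the unit steps east, north, west, south, in this order. The walk is
\[
U_\omega\,x\otimes\tau=\sum_{\tau'}C_\omega(x)_{\tau'\tau}\,(x+\tau')\otimes\tau' ,
\]
and the coins $C_\omega(x)\in U(4)$ are independent copies of
\begin{equation}\label{coin}
C=\diag(1,1,\zeta_1,\zeta_2)
\begin{pmatrix}-\gamma&\alpha&0&\beta\\ \alpha&\gamma&-\beta&0\\ 0&-\beta&-\gamma&\alpha\\ \beta&0&\alpha&\gamma\end{pmatrix}
\diag(\zeta_1,\zeta_2,1,1).
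\end{equation}
Here $(\alpha,\beta,\gamma)=(\sqrt X,\sqrt Y,1)/\sqrt{1+X+Y}$, and $\zeta_1,\zeta_2,X,Y$ are independent. The phases $\zeta_1,\zeta_2$ are uniform on the unit circle $\Ss$ and, for a parameter $0<u<1$,
\begin{equation}\label{law}
\mathbb P(X>r)=(1+r)^{-u},\qquad \mathbb P(Y>r)=(1+r)^{u-1},\qquad r\geq0.
\end{equation}
At each step the walker thus goes straight, left or right, with non-zero amplitudes. Below, $c$ denotes absolute constants.

\begin{thm}\label{main}
Let $0<u<1$. Almost surely, $\sigma(U_\omega)=\Ss$ and $U_\omega$ has no eigenvalues. Moreover, its spectral measures vanish on all Borel sets of Hausdorff dimension less than $1/2$. For all basis vectors $s,s'$ and all integers $t\geq2$,
\begin{equation}\label{decay}
\frac1t\sum_{m=0}^{t}\E\,|\bra s'|U_\omega^ms\ket|^2\leq c\,\frac{\log t}{\sqrt t}.
\end{equation}
\end{thm}

Let $P_\Lambda$ be the projector onto the sites of a box $\Lambda$ of $n\times n$ vertices. Let $T_\omega=P_\Lambda U_\omega P_\Lambda$, viewed as a non-unitary band matrix on the range of $P_\Lambda$.

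\begin{thm}\label{nonu}
For $0<u<1$, $n\geq2$, and all basis vectors $s,s'$ located in $\Lambda$,
\[
\sum_{m=0}^\infty\E\,|\bra s'|T_\omega^ms\ket|^2\leq c\sqrt n\,\log n .
\]
\end{thm}

\begin{rems}
i) By (\ref{decay}), the mean fraction of time that the walker spends within distance $t^{1/4-\epsilon}$ of its starting point, up to time $t$, tends to zero.\\
ii) Summing Theorem \ref{nonu} over $s'$ bounds the mean lifetime $\sum_m\E\|T_\omega^ms\|^2$ in the box by $c\,n^{5/2}\log n$. Summing over $s$ too, Schur's inequality gives
$\E\sum_{z\in\sigma(T_\omega)}(1-|z|^2)^{-1}\leq c\,n^{9/2}\log n$.
With high probability, the whole spectrum of $T_\omega$ therefore stays polynomially far from $\Ss$.\\
iii) The proof needs the particular law (\ref{law}). We do not decide whether the continuous spectrum is singular, and we do not expect the exponent $1/2$ to be optimal.
\end{rems}

The mechanism is as follows. The solutions of $U_\omega\psi=\psi$ can be written as quaternionic functions of the edges. Each of them carries a conserved current with values in $\R^3$, and by planarity this current has a stream function on the faces. A M\"obius map of $\R^3$ sends it to the stream function of a solution of another walk of the form (\ref{coin}). For the law (\ref{law}), the Jacobian of this change of disorder cancels at every interior face. Integration by parts along these transformations then bounds solutions inside a box, much as one proves Hardy's inequality in $\R^3$.

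The transformation is of binary Darboux type, see \cite{MS}. The law (\ref{law}) is a non-compact analog of Hurwitz's parametrization of Haar measure \cite{DF}. We were guided by the integrable loop model of \cite{MNR}, and the symmetry resembles the dual conformal symmetry of fishnet graphs \cite{CKLMZ}. No result from these works is used.

Section \ref{str} introduces the transfer matrices. Section \ref{sbox} reduces both theorems to a second moment estimate. The symmetry is established in Section \ref{smob}, and the estimate in Section \ref{sest}. One change of variables is left to an Appendix.

\section{Quaternionic Transfer Matrices}\label{str}

Let $\Hq=\C+j\C$ be the quaternions, and identify $\im\Hq$ with $\R^3$, with scalar product $h\cdot b=-\operatorname{Re}(hb)$. Scalars act on vectors from the right.

Orient the edges of $\Z^2$ to the east or to the north. We regard $x\otimes\tau$ as the edge from $x-\tau$ to $x$, traversed in that direction. A wave function then has two amplitudes on each edge $e$, namely $\psi_e^+$ along the orientation and $\psi_e^-$ against it. We set
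\[
\ffi_e=\psi_e^++j\psi_e^-\in\Hq .
\]
We say that $\ffi$ \emph{solves the equation at $x$} if $C_\omega(x)$ maps the amplitudes arriving at $x$ to those leaving $x$. The edges to the west, south, north and east of $x$ are numbered $1,2,3,4$. Let
\[
G=\{g\in M_2(\Hq)\ |\ g^*ig=i\}.
\]
This is a group, and its elements also satisfy $gig^*=i$.

\begin{lem}\label{transfer}
Let $N=\begin{pmatrix}0&1\\-1&0\end{pmatrix}$, $R=\alpha+\gamma N$ and $D=\diag(\zeta_1,\zeta_2)$. The equation at $x$ is equivalent to
\[
\binom{\ffi_3}{\ffi_4}=g\binom{\ffi_1}{\ffi_2},\qquad g=g(x)=\frac{R\,(1+\beta jN)\,D}{1-\beta^2}\in G .
\]
\end{lem}
\begin{proof}
With $\psi^\pm=(\psi_1^\pm,\psi_2^\pm)^T$ and $\chi^\pm=(\psi_3^\pm,\psi_4^\pm)^T$, the equation reads
\[
\chi^+=RD\psi^+-\beta N\chi^-,\qquad D^{-1}\psi^-=R^T\chi^--\beta ND\psi^+ .
\]
Since $D(\psi^++j\psi^-)=D\psi^++jD^{-1}\psi^-$, we may assume $D=1$. Using $RR^T=1-\beta^2$ and $N^2=-1$, we find
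\[
\chi^+=\frac{R(\psi^+-\beta N\psi^-)}{1-\beta^2},\qquad \chi^-=\frac{R(\psi^-+\beta N\psi^+)}{1-\beta^2},
\]
which is the stated formula. Finally, $1+\beta jN$ is Hermitian and $(1+\beta jN)\,i\,(1+\beta jN)=(1-\beta^2)i$, so $g\in G$.
\end{proof}

In particular, $\ffi\mapsto\ffi j$ preserves solutions. This is the time reversal of square $-1$.

For $g\in G$ with $g_{12}\neq0$, put $q=g_{12}^{-1}g_{11}$. The relation $gig^*=i$ shows that $|i+qi\bar q|=|g_{12}|^{-2}$. It also shows that $q$ determines each row of $g$ up to left multiplication by a phase in $\Ss$. The choice (\ref{law}) is made for the sake of the next lemma, proved in the Appendix.

\begin{lem}\label{qlaw}
The law of $q$ is proportional to $|i+qi\bar q|^{-2-u}d^4q=|g_{12}|^{4+2u}d^4q$.
\end{lem}

A \emph{gauge transformation} multiplies each $\ffi_e$ on the left by a phase and changes the $g(x)$ accordingly. It preserves $\bar\ffi_e\ffi'_e$ and $\bar\ffi_ei\ffi'_e$. If the gauge phases are independent and uniform, those of the edges $1,2$ at $x$ are absorbed by $D$. For gauge invariant quantities we may therefore assume that the $g(x)$ are independent, each obtained by sampling $q$ and then giving the two rows independent uniform phases.

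\section{Non-Unitary Restrictions to Boxes}\label{sbox}

From now on, an edge is one with at least one endpoint in $\Lambda$, and $\partial$ is the set of the $4n$ edges with exactly one. Let $\cS=\cS(g)$ be the space of all $\ffi$ solving the equation at every $x\in\Lambda$.

By Lemma \ref{transfer}, $\ffi\in\cS$ is freely determined by its \emph{initial values}, those on the $2n$ edges of $\partial$ on the west and south sides. The same holds for every staircase of $2n$ edges reached by applying transfer matrices one at a time. We equip $\cS\simeq\Hq^{2n}$ with the scalar product
\[
\bra\ffi,\ffi'\ket=\frac12\sum_{e\in\partial}\bar\ffi_e\ffi'_e .
\]
Given an orthonormal basis $\{\ffi^l\}$, we set $\Gamma_e=\sum_l|\ffi^l_e|^2$.

\begin{lem}\label{gamma}
The spectral radius of $T_\omega$ is less than one, and
\[
W=1+\sum_{m\geq1}(T_\omega^m+T_\omega^{*m})\geq0 .
\]
If the basis vector $s$, located in $\Lambda$, lies on the edge $e$, then $\bra s|Ws\ket=\Gamma_e$. Moreover, $\Gamma_e=1$ for $e\in\partial$, and $\E\,\Gamma_e=1$ for all $e$.
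\end{lem}
\begin{proof}
We drop $\omega$. The operator $I=1-TT^*$ projects onto the states entering $\Lambda$ through $\partial$. If $T\psi=\psi$, then $U\psi=\psi$ and $I\psi=0$. Thus $\psi$ gives a solution vanishing on $\partial$, and $\psi=0$. Multiplying all the phases $\zeta_1,\zeta_2$ by $z\in\Ss$ has the effect
\begin{equation}\label{rot}
U\mapsto zV_z^{-1}UV_z,\qquad T\mapsto zV_z^{-1}TV_z,\qquad V_z=1\otimes\diag(z,z,1,1).
\end{equation}
Hence $T$ has no eigenvalue on $\Ss$.

The solution with entering amplitudes $\xi\in\operatorname{Ran}I$ is given by $\psi=(1-T)^{-1}\xi$. As the coins are unitary, the entering and leaving amplitudes have equal norms, so $\|\ffi\|=\|\xi\|$. We sum $|\bra s|\psi\ket|^2$ over a complex orthonormal basis of $\cS$. On the one hand, this gives the diagonal entry of
\[
(1-T)^{-1}(1-TT^*)(1-T^*)^{-1}=W .
\]
On the other hand, $\{\ffi^l,\ffi^lj\}$ is such a basis, and multiplication by $j$ exchanges $|\psi^+_e|$ and $|\psi^-_e|$. So the sum equals $\Gamma_e$. For an entering state $s$ we have $\bra s|\psi\ket=\bra s|\xi\ket$, and the sum is $1$. Finally, (\ref{rot}) preserves the law, and averaging over $z$ gives $\E\bra s|Ws\ket=1$.
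\end{proof}

Our main estimate is the following.

\begin{thm}\label{second}
For all $n\geq2$ and all edges $e$, we have $\E\,\Gamma_e^2\leq c\sqrt n\,\log n$.
\end{thm}

\begin{proof}[Proof of Theorems \ref{main} and \ref{nonu}, given Theorem \ref{second}]
Average over $z$ in (\ref{rot}) and use Parseval's identity. Together with $W\geq0$, this yields
\[
\sum_{m\geq0}\E|\bra s'|T_\omega^ms\ket|^2\leq\E|\bra s'|Ws\ket|^2\leq\E\big[\bra s|Ws\ket\bra s'|Ws'\ket\big]\leq\max_e\E\,\Gamma_e^2 .
\]
This proves Theorem \ref{nonu}. If $s$ is at the center of a box of side $2t+1$, then $U_\omega^ms=T_\omega^ms$ for $m\leq t$, and (\ref{decay}) follows.

Let $\nu_s$ be the spectral measure of $s$, and let $0<a<1/2$. Summing (\ref{decay}) over dyadic blocks gives
\[
\E\sum_{m\geq1}m^{a-1}|\hat\nu_s(m)|^2<\infty .
\]
Convergence of this series is equivalent to finiteness of the energy $\iint|z-z'|^{-a}d\nu_s(z)d\nu_s(z')$, and a measure with finite $a$-energy vanishes on Borel sets of dimension less than $a$, see \cite{Ma}. Almost surely this applies to all $s$ and all rational $a<1/2$. The spectral projector of any Borel set of dimension less than $1/2$, in particular of any point, is then zero. By ergodicity $\sigma(U_\omega)$ is almost surely a fixed non-empty set, and by (\ref{rot}) this set is rotation invariant.
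\end{proof}

\section{M\"obius Transformations of the Disorder}\label{smob}

\subsection{Stream functions}

A \emph{face} is one of the $(n+1)^2$ unit squares having a vertex in $\Lambda$. The $4n$ outer ones are the boundary faces, and they include four corner faces. Let $o$ be the north-west corner face and $o'$ the south-east one. Denote by $e-$ and $e+$ the faces to the left and to the right of the edge $e$, and write $dk_e=k_{e+}-k_{e-}$ for a function $k$ on faces.

Since $g(x)\in G$, the current $\bar\ffi_ei\ffi'_e$ of two solutions is conserved at each vertex. There are thus unique skew-Hermitian forms $Q_f$ on $\cS$, indexed by the faces, such that
\[
Q_o=0,\qquad Q_{e+}(\ffi,\ffi')-Q_{e-}(\ffi,\ffi')=\bar\ffi_ei\ffi'_e .
\]

Given $g$, let $v\in\cS$ be Gaussian with density proportional to $\exp(-2\|v\|^2)$. Its real coordinates have variance $1/4$. Expectations now refer to the pair $(g,v)$. Set
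\[
h_f=Q_f(v,v)\in\im\Hq,\qquad k_f=Q_f(v,\ffi)\in\Hq\quad(\ffi\in\cS).
\]
Then $dh_e=\bar v_eiv_e$ and $dk_e=\bar v_ei\ffi_e$. Almost surely no $v_e$ vanishes. Thus $h$ and $k$ determine $v$ and $\ffi$ up to gauge, and
\begin{equation}\label{cur}
\bar\ffi_ei\ffi'_e=-\overline{dk_e}\,(dh_e)^{-1}\,dk'_e .
\end{equation}

\subsection{The transformation}

Fix $b\in\im\Hq$ and define
\[
m_f=1+h_fb,\qquad \mu_f=|m_f|,\qquad \tilde h_f=m_f^{-1}h_f,\qquad \tilde k_f=m_f^{-1}k_f .
\]
Almost surely no $m_f$ vanishes, because $h_f$ is homogeneous in $v$. Note that $\bar m_f=1+bh_f$, that $bm_f=\bar m_fb$, and that $\tilde h_f=h_f\bar m_f^{-1}$ is imaginary. On an edge $e$, whose name we suppress, we have
\begin{equation}\label{dk}
d\tilde k=m_+^{-1}(dk-dh\,b\,\tilde k_-)=m_-^{-1}(dk-dh\,b\,\tilde k_+),\qquad d\tilde h=m_+^{-1}\,dh\,\bar m_-^{-1}.
\end{equation}

Choose $\tilde v_e$ with $\bar{\tilde v}_ei\tilde v_e=d\tilde h_e$, which fixes it up to gauge. Define $\tilde\ffi_e$ by $\bar{\tilde v}_ei\tilde\ffi_e=d\tilde k_e$. With $\lambda_e=(\bar{\tilde v}_ei)^{-1}m_{e+}^{-1}\bar v_ei$, formula (\ref{dk}) gives
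\begin{equation}\label{phit}
\tilde\ffi_e=\lambda_e(\ffi_e-v_eb\,\tilde k_{e-}),\qquad |\lambda_e|^2=\frac{\mu_{e-}}{\mu_{e+}},\qquad |\tilde v_e|^2=\frac{|v_e|^2}{\mu_{e-}\mu_{e+}} .
\end{equation}

\begin{lem}\label{darboux}
There are matrices $\tilde g(x)\in G$ such that $\ffi\mapsto\tilde\ffi$ is an isomorphism from $\cS(g)$ to $\cS(\tilde g)$. It sends $v$ to $\tilde v$, and
\begin{equation}\label{Qt}
\tilde Q_f(\tilde\ffi,\tilde\ffi')=Q_f(\ffi,\ffi')+\bar k_f\,b\,\tilde k'_f .
\end{equation}
At each vertex,
\begin{equation}\label{qt}
\tilde g_{12}=\lambda_3g_{12}\lambda_2^{-1},\qquad \tilde q=\lambda_2\,q\,\lambda_1^{-1}+r,
\end{equation}
where $\lambda_1,\lambda_2,r$ depend only on the values of $v,\tilde v$ on the edges $1,2$ and of $h$ on the adjacent faces. On gauge classes, the map $\Phi_b:(g,v)\mapsto(\tilde g,\tilde v)$ has inverse $\Phi_{-b}$.
\end{lem}
\begin{proof}
Apply (\ref{cur}) to the transformed quantities. Use the second expression in (\ref{dk}) for $d\tilde k$ and the first for $d\tilde k'$. This gives
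\begin{align}
\bar{\tilde\ffi}i\tilde\ffi'&=-(\overline{dk}-\bar{\tilde k}_+b\,dh)\,(dh)^{-1}(dk'-dh\,b\,\tilde k'_-)\nonumber\\
&=\bar\ffi i\ffi'+\overline{dk}\,b\,\tilde k'_-+\bar{\tilde k}_+b\,m_+\,d\tilde k'
=\bar\ffi i\ffi'+d(\bar k\,b\,\tilde k').\label{edgeid}
\end{align}

Now work at one vertex, with adjacent faces $NW,SW,SE,NE$. The formulas above apply to any local solution $\ffi$ and any $k$ with $dk=\bar vi\ffi$. One such pair is $(vb,m)$, and it has $\tilde k=1$, $\tilde\ffi=0$. Subtracting a multiple of it, we may assume $k_{NW}=0$ without changing $\tilde\ffi$. Then (\ref{phit}) reads
\[
\binom{\tilde\ffi_1}{\tilde\ffi_2}=A\binom{\ffi_1}{\ffi_2},\qquad
A=\begin{pmatrix}\lambda_1&0\\-\lambda_2v_2b\,m_{SW}^{-1}\bar v_1i&\lambda_2\end{pmatrix}.
\]
On the edges $3,4$ we get a similar matrix $A'$, with diagonal $\lambda_3,\lambda_4$. Put $\tilde g=A'gA^{-1}$. Its first row gives (\ref{qt}). The last term in (\ref{edgeid}) has the same sum over the edges $1,2$ as over the edges $3,4$, so $\tilde g\in G$.

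Thus $\tilde\ffi\in\cS(\tilde g)$ for all $\ffi\in\cS(g)$, and (\ref{edgeid}) yields (\ref{Qt}). On initial values, ordered from $o$ to $o'$, the map $\ffi\mapsto\tilde\ffi$ is triangular with diagonal $\lambda_e$, hence invertible. The last claim follows from $1-\tilde h_fb=m_f^{-1}$.
\end{proof}

\subsection{Quasi-invariance}

Let $\mathcal J_b$ be the Jacobian of $\ffi\mapsto\tilde\ffi$ between the real Euclidean spaces $\cS(g)$ and $\cS(\tilde g)$. Put $\kappa_f=1-u$ for the corners $o,o'$, and $\kappa_f=u$ for the two other corners.

\begin{prop}\label{quasi}
For every bounded gauge invariant function $F$ of $(g,v)$, we have $\E[\rho_b\,F\circ\Phi_b]=\E F$, where
\begin{equation}\label{rho}
\rho_b=\mathcal J_b\ \prod_{e\in\partial}\frac{|\tilde v_e|^2\exp(-|\tilde v_e|^2)}{|v_e|^2\exp(-|v_e|^2)}\ \prod_{f\ \mathrm{corner}}\mu_f^{-\kappa_f}.
\end{equation}
\end{prop}
\begin{proof}
We give the $\tilde v_e$ independent uniform phases. We first replace the Gaussian law of $v$ by Lebesgue measure on its initial values, and change variables step by step.

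The map $v_e\mapsto\bar v_eiv_e$ sends Lebesgue measure on $\Hq$ to a multiple of $d^3y/|y|$, with uniform measure on the fibers. So the values of $h$ on the faces along the west and south sides have the measure $\prod_{f\neq o}d^3h_f\prod_e|dh_e|^{-1}$. By (\ref{dk}), the map $h_f\mapsto\tilde h_f$ is conformal with ratio $\mu_f^{-2}$. This first step therefore contributes the factor
\begin{equation}\label{init}
\prod_f\mu_f^{-6}\prod_e\mu_{e-}\mu_{e+},
\end{equation}
where the products run along these two sides and $\mu_o=1$.

Next, go through the vertices, each after its west and south neighbors. Given the previous steps, (\ref{qt}) is an affine change of the variable $q$ with Jacobian $|\lambda_2|^4|\lambda_1|^{-4}$, and the rows of $\tilde g$ have independent uniform phases. By Lemma \ref{qlaw}, $\tilde g(x)$ has the law of $g(x)$ once we weight by
\begin{equation}\label{vertex}
\Big(\frac{|\lambda_3|}{|\lambda_2|}\Big)^{4+2u}\frac{|\lambda_2|^4}{|\lambda_1|^4}
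=\mu_{NW}^{u}\,\mu_{SE}^{u}\,\mu_{SW}^{2-u}\,\mu_{NE}^{-2-u}.
\end{equation}

We collect the exponents in (\ref{init}) and (\ref{vertex}). An interior face occurs once in each of the four positions, so its exponent is
\[
u+u+(2-u)+(-2-u)=0 .
\]
A boundary face other than a corner has exponent $-2$. The corners $o,o'$ have exponent $u-5$, and the two other corners have exponent $-2-u$.

It remains to restore the Gaussian density. It is proportional to $\Delta\exp(-\sum_{e\in\partial}|v_e|^2)$, where $\Delta$ is the ratio of the Euclidean volume of $\cS$ to Lebesgue measure on initial values. On initial values, $\ffi\mapsto\tilde\ffi$ has real determinant $\prod_e|\lambda_e|^4=\mu_{o'}^{-2}$. Hence $\tilde\Delta/\Delta=\mathcal J_b\,\mu_{o'}^2$, and the exponent of $o'$ becomes $-2-(1-u)$. That of $o$ is immaterial. Each boundary face is adjacent to two edges of $\partial$, so by (\ref{phit}) the product of $\mu_f^{-2}$ over the boundary faces equals $\prod_{e\in\partial}|\tilde v_e|^2/|v_e|^2$. This gives (\ref{rho}).
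\end{proof}

\section{The Second Moment Estimate}\label{sest}

\subsection{Integration by parts}

Using an orthonormal basis, we identify forms on $\cS$ with quaternionic matrices. We write $\tr$ for the real part of the trace, which is cyclic. We also write $(A,B)=\tr A^*B$, $\|A\|_2^2=(A,A)$ and $\{A,B\}=AB+BA$. Let $\ell_e$ be the row vector with $\ell_e\ffi=\ffi_e$, and set
\[
P_e=\ell_e^*\ell_e,\qquad J_e=\ell_e^*\,i\,\ell_e=Q_{e+}-Q_{e-},\qquad Q_e=\tfrac12(Q_{e+}+Q_{e-}).
\]
Then $\tr P_e=\|J_e\|_2=\Gamma_e$. With $\Sigma=\sum_e\Gamma_e$, we have $\|Q_f\|_2\leq\Sigma$ for all $f$, and $\E\,\Sigma<\infty$ by Lemma \ref{gamma}. For skew-Hermitian $B$, define the Hermitian matrix
\[
M(B)=\frac12\sum_{e\in\partial}(P_eBQ_e+Q_eBP_e).
\]

\begin{lem}\label{bounds}
We have $\|M(B)\|\leq4\|B\|_2$, and $\|Q_f\|_2\leq2\sqrt{2n}$ for every boundary face $f$.
\end{lem}
\begin{proof}
The matrix $L$ with rows $\ell_e$, $e\in\partial$, satisfies $L^*L=2$. Joining $o$ to $f$ along the boundary gives $Q_f=\sum_{e\in\partial}\theta_eJ_e$ with $\theta_e\in[-1,1]$. Hence $\|Q_f\|\leq2$, which implies the second bound.

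Likewise, for $e\in\partial$ we have $Q_e=\sum_{e'\in\partial}\theta_{ee'}J_{e'}$ with $\theta_{ee'}\in[-1,1]$. Thus
\[
\sum_{e\in\partial}P_eBQ_e=L^*\big(\theta\circ(LBL^*)\big)\,iL,
\]
where $\circ$ is the entrywise product. Entrywise multiplication by $\theta$ does not increase $\|\cdot\|_2$, and the first bound follows.
\end{proof}

Replace $b$ by $\epsilon b$, and let $\delta_b$ denote the derivative at $\epsilon=0$. Put $B=vbv^*$ and $h_e=\bra v,Q_ev\ket$. The definitions and (\ref{phit}) give
\begin{gather*}
\delta_bh_f=-h_fbh_f,\qquad \delta_b\log\mu_f=-b\cdot h_f,\qquad \delta_b|v_e|^2=2(b\cdot h_e)|v_e|^2,\\
\delta_b|\ffi_e|^2=(b\cdot dh_e)|\ffi_e|^2-2\operatorname{Re}(\bar\ffi_ev_eb\,k_{e-})=-\bra\ffi,(P_eBQ_e+Q_eBP_e)\ffi\ket .
\end{gather*}
The last step uses $(b\cdot dh_e)|\ffi_e|^2=-\operatorname{Re}(\bar\ffi_ev_eb\,dk_e)$.

The image of our basis thus has Gram matrix $1-\epsilon M(B)+O(\epsilon^2)$. A real trace being four times $\tr$, we get $\delta_b\log\mathcal J_b=-2\tr M(B)$, and
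\begin{equation}\label{score}
\delta_b\rho_b=-2\tr M(B)+2\sum_{e\in\partial}(1-|v_e|^2)\,b\cdot h_e+\sum_{f\ \mathrm{corner}}\kappa_f\,b\cdot h_f .
\end{equation}
We orthonormalize the image basis by the inverse square root of its Gram matrix. By the above and (\ref{Qt}), the derivatives of our matrices are then
\begin{equation}\label{deriv}
\begin{aligned}
\nabla_BP_e&=-P_eBQ_e-Q_eBP_e+\tfrac12\{M(B),P_e\},\\
\nabla_BQ_f&=-Q_fBQ_f+\tfrac12\{M(B),Q_f\}.
\end{aligned}
\end{equation}
These expressions are real linear in $B$. Together with the chain rule, they define $\nabla_B$ on smooth functions of the matrices, for every skew-Hermitian $B$.

Fix an edge $e_0$. We write $Q,Q_\pm,J,P,\Gamma$ for the quantities attached to it, and set
\[
Z=\tfrac12\big(\|Q_+\|_2^2+\|Q_-\|_2^2\big)=\|Q\|_2^2+\tfrac14\Gamma^2\leq\Sigma^2 .
\]

\begin{prop}\label{ward}
Let $w$ be a smooth function of $(\Gamma,Z,\Sigma)$ which vanishes for large $\Sigma$. Then
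\begin{equation}\label{wardid}
\E[wZ]=\E[\nabla_Qw]+\sum_{f\ \mathrm{corner}}\kappa_f\,\E[w\,(Q,Q_f)].
\end{equation}
\end{prop}
\begin{proof}
Let $h=\bra v,Qv\ket$. We apply Proposition \ref{quasi}, with parameter $\epsilon b$, to the function $(b\cdot h)\,w$ multiplied by a smooth cutoff in $\|v\|^2$.

On a set where $\Sigma$ and $\|v\|$ are bounded, all transformed quantities have uniformly bounded $\epsilon$-derivatives for small $\epsilon$, by (\ref{phit}) and (\ref{Qt}). Since $\Phi_{\epsilon b}^{-1}=\Phi_{-\epsilon b}$, the transformed function is supported in one such set for all small $\epsilon$. We may therefore differentiate under the expectation. On the support of $w$, the resulting integrand is bounded by a polynomial in $\|v\|$, so the cutoff can be removed.

We sum over $b\in\{i,j,ij\}$. The linear map $b\mapsto h_fbh_f=|h_f|^2b-2(h_f\cdot b)h_f$ of $\R^3$ has trace $|h_f|^2$. We obtain
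\begin{equation}\label{pre}
\tfrac12\,\E\big[w\,(|h_+|^2+|h_-|^2)\big]=\E[\nabla_{vhv^*}w]+\E[wS],
\end{equation}
where $S$ is the right hand side of (\ref{score}) evaluated at $b=h$.

We now take the expectation $\E_v$ over $v$ at fixed $g$. For skew-Hermitian $A,A'$,
\begin{equation}\label{wick}
\E_v\big[v\bra v,Av\ket v^*\big]=\tfrac32A,\qquad \E_v\big[\bra v,Av\ket\cdot\bra v,A'v\ket\big]=\tfrac32(A,A').
\end{equation}
To see the first formula, diagonalize $A$ with eigenvalues in $i\R$. The coordinates $\xi$ of $v$ are independent and symmetric, with $\E\,\bar\xi i\xi=0$ and $\E|\xi|^4=3/2$. The second formula follows by pairing the first with $A'$. The first two terms of (\ref{pre}) thus equal $\frac32\E[wZ]$ and $\frac32\E[\nabla_Qw]$.

For $e\in\partial$, $P_e$ is a rank one projector, because $\Gamma_e=1$. Gaussian integration by parts and (\ref{wick}) give
\begin{align*}
\E_v\big[(|v_e|^2-1)\,h\cdot h_e\big]&=\tfrac14\,\E_v\big[\bra v,\{P_e,Q\}v\ket\cdot h_e+h\cdot\bra v,\{P_e,Q_e\}v\ket\big]\\
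&=-\tfrac34\tr(P_eQQ_e+Q_eQP_e).
\end{align*}
The second term of (\ref{score}) therefore contributes $3\tr M(Q)$ to $\E_vS$. The first contributes $-3\tr M(Q)$. Only the corners remain, so $\E_vS=\frac32\sum_f\kappa_f(Q,Q_f)$.
\end{proof}

\begin{rem}
For $n=1$ we may take $w=1$. If $e_0$ is the west edge, (\ref{wardid}) reduces to $u\,\E\alpha^2=(1-u)\,\E\beta^2$. This can be checked directly from (\ref{law}): after an integration by parts, both sides equal $\E[(1+X)(1+Y)/(1+X+Y)^2]$.
\end{rem}

\subsection{Proof of Theorem \ref{second}}

Write $P=\Gamma\eta\eta^*$ with $\|\eta\|=1$, and let $y=\|Q\eta\|^2\leq Z$. Let $M=M(Q)$, so that $\|M\|\leq4\sqrt Z$ by Lemma \ref{bounds}. By (\ref{deriv}),
\begin{equation}\label{dG}
\nabla_Q\Gamma=-2\tr(PQ^2)+\tr(MP)\leq\Gamma\,(2y+\|M\|).
\end{equation}
Since $Q_\pm=Q\pm J/2$, we also have
\[
\sum_\pm\tr(Q_\pm^3Q)=2\tr Q^4+\|QJ\|_2^2+\tfrac12\tr\big((QJ)^2\big)\geq2\tr Q^4\geq2y^2 .
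\]
Consequently,
\begin{equation}\label{dZ}
\nabla_QZ=\sum_\pm\tr(Q_\pm^3Q)+\sum_\pm\tr(MQ_\pm^*Q_\pm)\geq2y^2-2Z\|M\| .
\end{equation}

For $0<p<1$ and $H\geq1$, we choose
\[
w=(1+\Gamma)^p\,(1+Z)^{-p/2}\,(1+Z/H)^{-1/2}.
\]
The function $2y-y^2/(1+Z)$ increases on $[0,Z]$, and its value at $y=Z$ is at most $Z+\sqrt Z$. Hence (\ref{dG}) and (\ref{dZ}) imply
\begin{equation}\label{dw}
\nabla_Q\log w\leq p\Big(2y-\frac{y^2}{1+Z}\Big)+3\|M\|\leq pZ+13\sqrt Z .
\end{equation}

We apply Proposition \ref{ward} to $w\,\chi(\Sigma/H')$, where $0\leq\chi\leq1$ is smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. From $\Gamma\leq2\sqrt Z$ we get $w\sqrt Z\leq3\sqrt H$. In particular, $\E[wZ]\leq3\sqrt H\,\E\Sigma$ is finite. By (\ref{deriv}), $|\nabla_Q\Sigma|\leq\sqrt Z\,(2\Sigma^2+4\Sigma)$. The term in which $\nabla_Q$ falls on $\chi$ is thus at most $c\sqrt H\,\E[\Sigma\,;\Sigma\geq H']$, which tends to zero as $H'\to\infty$.

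By Lemma \ref{bounds} and $\sum_f\kappa_f=2$, we have $|\sum_f\kappa_f(Q,Q_f)|\leq6\sqrt{nZ}$. Inserting this and (\ref{dw}) in (\ref{wardid}) gives
\[
\E[wZ]\leq K\,\E[w\sqrt Z],\qquad K=\frac{19\sqrt n}{1-p}.
\]
The event $\sqrt Z>2K$ contributes at most $\frac12\E[wZ]$ to the right hand side. On its complement, $w\sqrt Z\leq(1+\Gamma)(2K)^{1-p}$. Since $\E\,\Gamma=1$, we conclude that
\[
\E[wZ]\leq2\,(2K)^{2-p}.
\]

Let $H\to\infty$, by monotone convergence. The function $Z(1+Z)^{-p/2}$ is increasing and $Z\geq\Gamma^2/4$, so the limit of $wZ$ is at least $\Gamma^2/4$. Therefore
\[
\E\,\Gamma^2\leq8\Big(\frac{38\sqrt n}{1-p}\Big)^{2-p}.
\]
The choice $1-p=1/\log(n+1)$ ends the proof. \qed

\appendix
\section{Proof of Lemma \ref{qlaw}}

By Lemma \ref{transfer},
\[
g_{11}=\frac{(\alpha-\beta\gamma j)\zeta_1}{1-\beta^2},\qquad g_{12}=\frac{(\gamma+\alpha\beta j)\zeta_2}{1-\beta^2}.
\]
Using $\gamma^2+\alpha^2\beta^2=(1-\alpha^2)(1-\beta^2)$, we find
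\[
|g_{12}|^2=\frac{1+Y}{1+X},\qquad q=\frac{\alpha\gamma\,\zeta_1\bar\zeta_2-\beta\,\bar\zeta_1\bar\zeta_2\,j}{1-\alpha^2}.
\]
The phases of the two complex components of $q$ are independent and uniform, and they are independent of $X,Y$. The squared moduli of these components are
\[
r_1=\frac X{(1+Y)^2},\qquad r_2=\frac Y{1+Y}+Yr_1 .
\]
The map $(X,Y)\mapsto(r_1,r_2)$ is a bijection of the open quadrant, with Jacobian $(1+X)(1+Y)^{-4}$. By (\ref{law}), the density of $(r_1,r_2)$ is thus proportional to
\[
(1+X)^{-1-u}(1+Y)^{u-2}\,\frac{(1+Y)^4}{1+X}=|g_{12}|^{4+2u}.
\]
Lebesgue measure $d^4q$ is a multiple of $dr_1\,dr_2$ times the uniform measure on the two phases, and the lemma follows. \qed

\begin{thebibliography}{CKLMZ}
\bibitem[ASW]{ASW} A. Ahlbrecht, V. B. Scholz, A. H. Werner, Disordered quantum walks in one lattice dimension, \emph{J. Math. Phys.} {\bf 52} (2011).
\bibitem[ABJ]{ABJ} J. Asch, O. Bourget, A. Joye, Dynamical localization of the Chalker--Coddington model far from transition, arXiv:1112.4093.
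\bibitem[CKLMZ]{CKLMZ} D. Chicherin, V. Kazakov, F. Loebbert, D. M\"uller, D.-l. Zhong, Yangian symmetry for fishnet Feynman graphs, \emph{Phys. Rev. D} {\bf 96} (2017).
\bibitem[DF]{DF} P. Diaconis, P. J. Forrester, Hurwitz and the origins of random matrix theory in mathematics, \emph{Random Matrices Theory Appl.} {\bf 6} (2017).
\bibitem[GKS]{GKS} F. Germinet, A. Klein, J. Schenker, Dynamical delocalization in random Landau Hamiltonians, \emph{Ann. of Math.} {\bf 166} (2007).
\bibitem[HJ1]{HJ1} E. Hamza, A. Joye, Spectral properties of non-unitary band matrices, arXiv:1403.3824.
\bibitem[HJ2]{HJ2} E. Hamza, A. Joye, Spectral transition for random quantum walks on trees, \emph{Commun. Math. Phys.} {\bf 326} (2014).
\bibitem[HLN]{HLN} S. Hikami, A. I. Larkin, Y. Nagaoka, Spin-orbit interaction and magnetoresistance in the two dimensional random system, \emph{Prog. Theor. Phys.} {\bf 63} (1980).
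\bibitem[J]{J} A. Joye, Dynamical localization for $d$-dimensional random quantum walks, \emph{Quantum Inf. Process.} {\bf 11} (2012).
\bibitem[JM]{JM} A. Joye, M. Merkli, Dynamical localization of quantum walks in random environments, \emph{J. Stat. Phys.} {\bf 140} (2010).
\bibitem[JSW]{JSW} A. Joye, A. Schaefer, S. Warzel, Dynamical localization for general scattering quantum walks, arXiv:2602.12760.
\bibitem[MNR]{MNR} M. J. Martins, B. Nienhuis, R. Rietman, Intersecting loop model as a solvable super spin chain, \emph{Phys. Rev. Lett.} {\bf 81} (1998).
\bibitem[Ma]{Ma} P. Mattila, \emph{Fourier Analysis and Hausdorff Dimension}, Cambridge University Press, 2015.
\bibitem[MS]{MS} V. B. Matveev, M. A. Salle, \emph{Darboux Transformations and Solitons}, Springer, 1991.
\bibitem[OFRM]{OFRM} H. Obuse, A. Furusaki, S. Ryu, C. Mudry, Two-dimensional spin-filtered chiral network model for the $\Z_2$ quantum spin-Hall effect, \emph{Phys. Rev. B} {\bf 76} (2007).
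\bibitem[O1]{O1} OpenAI, Absolutely continuous spectrum for weak-disorder Anderson models in dimensions at least three, preprint (2026), github.com/openai/math.
\bibitem[O2]{O2} OpenAI, Pure-point spectrum for the two-dimensional Anderson model at every positive disorder, preprint (2026), github.com/openai/math.
\end{thebibliography}
\end{document}
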